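# Stability conditions and complex reflection groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W\subset GL(V)$ be an irreducible complex reflection group of rank $n$, generated by $n$ reflections of order two, and different from $G_{24}$ and $G_{27}$. We construct a triangulated category $\mathcal D_W$ and prove that a connected component of its space of equivariant stability conditions is isomorphic to the orbit space $V/W$. The central charges are exponential periods. The result covers the non-real groups $G(p,p,n)$, $G_{29}$, $G_{33}$ and $G_{34}$.

## 1. Introduction

Bridgeland, Qiu and Sutherland [BQS] identified the space of stability conditions of the $A_2$ quiver with the orbit space $\mathfrak h/W$, in such a way that central charges become oscillating integrals. This paper shows that the same phenomenon occurs for complex reflection groups. The precise statement is Theorem 1.1, and three aspects of it deserve mention.

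First, it applies to groups which have no Weyl chambers and no Dynkin quiver. Second, the proof never classifies hearts or stable objects: we build stability conditions near infinity in $V/W$ and continue them inwards by a Hartogs argument. Third, this continuation produces Serre-invariant stability conditions, whose dimensions for $G_{29}$, $G_{33}$ and $G_{34}$ are $7/5$, $11/9$ and $9/7$.

### 1.1. Statement of results

Let $W\subset GL(V)$ be an irreducible complex reflection group of rank $n\ge2$, generated by $n$ reflections of order two. Every irreducible well-generated group of rank at least two has the same discriminant as such a group [Be2, §2]. We exclude $G_{24}$ and $G_{27}$ throughout.

Each remaining group has a diagram with $n$ vertices. At most one edge is *special*, with label $p$, and the other edges are *ordinary*, with label $3$. For real $W$ this is the Coxeter diagram, an edge being special if its label exceeds $3$. We put $p=2$ if there is no such edge. For non-real $W$ the diagram is a triangle containing the special edge, with chains of ordinary edges attached as follows.

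| $W$ | $p$ | attached chains |
|---|---|---|
| $G(p,p,n)$, $p,n\ge 3$ | $p$ | $n-3$ vertices, opposite the special edge |
| $G_{29}$ | $4$ | one vertex, at an end of the special edge |
| $G_{33}$ | $3$ | one vertex at each end of the special edge |
| $G_{34}$ | $3$ | one vertex at one end and two at the other |

The vertices will be numbered so that the triangle is $j<k<l$, with special edge $jl$.

Put $q=e^{2\pi i/p}$. A *$p$-complex* is a finite-dimensional graded vector space with an operator $\partial$ of degree one satisfying $\partial^p=0$. These form a rigid monoidal category under the rule
$$\partial(a\otimes b)=\partial a\otimes b+q^{\deg a}a\otimes\partial b.$$
Let $\mathbf 1$ and $L$ denote $\mathbb C$ in degrees $0$ and $-1$, and let $X$ be the non-split extension $0\to\mathbf 1\to X\to L\to0$.

Define an algebra $A=\bigoplus_{j\le k}A_{jk}$ in $p$-complexes as follows. Put $A_{jj}=\mathbf 1$. For $j<k$ let $A_{jk}$ be $X$, $\mathbf 1$ or $0$, according as $jk$ is a special edge, an ordinary edge or not an edge. The only non-zero product not involving a unit occurs in the triangle, where $A_{jk}\otimes A_{kl}\to A_{jl}$ is the inclusion $\mathbf 1\to X$.

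Let $\mathcal D=\mathcal D_W$ be the derived category of $A$, as defined in Section 2.4. It is glued from $n$ copies of $D^b(A_{p-1})$. We write $\operatorname{Stab}^q(\mathcal D)$ for the manifold of stability conditions $(Z,\mathcal P)$ which have the support property and satisfy
$$Z(M\otimes L)=qZ(M),\qquad \mathcal P(\phi)\otimes L=\mathcal P(\phi+2/p).$$
A class map $\operatorname{cl}\colon K_0(\mathcal D)\to V^*$ identifies the central charges satisfying the first equation with $V$.

Let $f_1,\dots,f_n$ be basic invariants of $W$, of degrees $d_1\le\dots\le d_n=h$. They identify $V/W$ with $Y\times\mathbb C$, where $Y=\mathbb C^{n-1}$. By [Be2, Theorem 2.4] they can be chosen so that the discriminant $\Delta$ has an equation
$$\lambda^n+a_2(y)\lambda^{n-2}+\dots+a_n(y)=\prod_j(\lambda-u_j)=0,\qquad (y,\lambda)\in Y\times\mathbb C.$$
We call the $u_j$ the *critical values* of $y$.

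Fix $v\in V$ lying over $(0,1)$, and let $c\in W$ be the Coxeter element with $cv=e^{2\pi i/h}v$. On the region $\operatorname{Re}\lambda>\max_j\operatorname{Re}u_j$, let $x(y,\lambda)\in V$ be the branch of the inverse of the quotient map with $x(0,\lambda)=\lambda^{1/h}v$.

**Theorem 1.1.** *There is a connected component $\operatorname{Stab}^q_*(\mathcal D_W)\subset\operatorname{Stab}^q(\mathcal D_W)$ and an isomorphism of complex manifolds*
$$\operatorname{Stab}^q_*(\mathcal D_W)\cong V/W .$$
*The stability condition corresponding to $(y,b)\in V/W$ has central charge*
$$(c-1)^{-1}\int_\gamma e^{\,b-\lambda}\,x(y,\lambda)\,d\lambda\ \in V,$$
*where $\gamma$ starts at $+\infty$, encircles all the critical values anticlockwise, and returns to $+\infty$.*

**Corollary 1.2.** *Let $S$ be the Serre functor of $\mathcal D_W$. The stability condition corresponding to $0\in V/W$ satisfies*
$$S\,\mathcal P(\phi)=\mathcal P\big(\phi+2-\tfrac2p-\tfrac2h\big).$$

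When $p=2$, the category $\mathcal D_W$ is the derived category of a Dynkin quiver and the equivariance condition is empty. For $A_2$, the substitution $\lambda=-x^3-ax$ and an integration by parts give the integrals $\int e^{x^3+ax+b}dx$ of [BQS, Theorem 1.1(b)].

We do not prove that $\operatorname{Stab}^q(\mathcal D_W)$ is connected, and we do not treat the Calabi–Yau analogue of the theorem. For $G_{29}$, $G_{33}$ and $G_{34}$ we use published presentations of the braid groups which were obtained by computer.

### 1.2. Related work

The $A_2$ case of Theorem 1.1 was conjectured by Takahashi and proved in [BQS]. Type $A_n$ follows from the work of Haiden, Katzarkov and Kontsevich [HKK], and its Calabi–Yau version is due to Ikeda [Ik1]. For ADE quivers, Bridgeland described the stability spaces in Calabi–Yau dimension two [Br2], and Qiu and Woolf proved contractibility [QW]. Other real reflection groups have been reached using fusion categories [QZ, HeL]. We know of no earlier realisation of the orbit space as a space of stability conditions for any of the non-real groups in the table. These orbit spaces do carry flat structures generalising Saito's [KMS], which is what suggests the theorem.

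The homological algebra of $p$-complexes comes from [Ka, Kh, Qi]. The equivariance condition is of the kind introduced by Toda [To]; see also [IQ]. Stability conditions with coefficients in $D^b(A_2)$ appear in [HKS]. Periodic semiorthogonal decompositions are studied in [DKS]. The idea that exponential asymptotics of central charges should lead to glued stability conditions [CP] is taken from [HL].

We claim no novelty for the general facts of Section 4.1, but include proofs. The maximum principle there is modelled on Denef's attractor flow [De]. Lemma 4.6 is a local form of Bochner's tube theorem.

## 2. Braid groups and exceptional collections

In this section we divide $Y$ into chambers, and attach a semiorthogonal decomposition of $\mathcal D$ to each of them.

**2.1.** Let $\mathcal K\subset Y$ be the hypersurface where two critical values coincide. Let $U\subset Y$ be the open set where the numbers $\operatorname{Im}u_j$ take at least $n-1$ distinct values. Its complement has real codimension two, so $U$ is connected.

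A *chamber* is a connected component of the set where all the $\operatorname{Im}u_j$ are distinct. On a chamber we number the critical values so that $\operatorname{Im}u_1>\dots>\operatorname{Im}u_n$. The remaining points of $U\setminus\mathcal K$ form the *walls*.

For $y$ in a chamber, let $\gamma_j$ be the anticlockwise loop around the ray $u_j+\mathbb R_{\ge0}$, based near $+\infty$. It defines an element $s_j$ of the braid group $B(W)=\pi_1(V/W\setminus\Delta)$, depending only on the chamber. Continuation along $\gamma_j$ takes $x$ to $r_jx$, for a reflection $r_j$. We have $\gamma=\gamma_1\cdots\gamma_n$ and $c=r_1\cdots r_n$. The eigenvalues of $c$ are $e^{2\pi i(1-d_j)/h}$, so $c-1$ is invertible.

Consider a wall on which $u_j$ and $u_{j+1}$ are level, with $u_j$ to the right. Crossing it performs the Hurwitz move
$$(s_j,s_{j+1})\mapsto(s_js_{j+1}s_j^{-1},s_j).\tag{2.1}$$

Put $\mathfrak u=\{u\in\mathbb C^n:\sum u_j=0\}$. We use the following results of Bessis [Be2, §§5–8]; see also [Do].

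* **(B1)** The critical values define a finite morphism $Y\to\mathfrak u/S_n$, unramified outside $\mathcal K$. The multiplicity of $\Delta$ at the image of a point of $V$ is the rank of the stabiliser of that point.
* **(B2)** In any chamber, a subfamily of $k$ of the $r_j$ generates a parabolic subgroup of rank $k$, and its ordered product is a Coxeter element of that subgroup. Two elements $s_j,s_l$ satisfy the Artin relation whose length is the order of $r_jr_l$.

**2.2.** We also need the known presentations of $B(W)$.

* **(B3)** There is a chamber $C_0$ for which $B(W)$ is presented on $s_1,\dots,s_n$ by the Artin relations of the diagram together with, for a triangle $j<k<l$ with special edge $jl$, the relation
$$(s_ks_ls_j)^2=(s_ls_js_k)^2.\tag{2.2}$$

This follows from [Be1] for real groups, and from [BMR, BC] for $G(p,p,n)$. The remaining presentations were found in [BM] and proved in [Be2]. That their generators occur in the Hurwitz orbit is recorded in [MM].

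A cyclic permutation of $(s_1,\dots,s_n)$ is conjugate to a member of the Hurwitz orbit, which allows us to put the special edge in the stated position. The generators of the triangle generate a copy of the braid group of $G(p,p,3)$ [BMR, Proposition 2.29], and this fixes the order of the letters in (2.2). From now on we number the vertices by means of $C_0$.

Fix an invariant Hermitian form on $V^*$, antilinear in the first variable. We normalise roots by $(\alpha,\alpha)=2$, so that the reflection in $\alpha$ is $\beta\mapsto\beta-(\alpha,\beta)\alpha$.

**Lemma 2.1.** *The reflections of $C_0$ have roots $\alpha_j$ such that, for $j<k$, the number $(\alpha_j,\alpha_k)$ is $1+q$, $1$ or $0$, according as $A_{jk}$ is $X$, $\mathbf 1$ or $0$.*

*Proof.* The absolute values are correct by (B2), and the arguments can be adjusted along any spanning tree. It remains to compute $z=(\alpha_j,\alpha_l)$ in the triangle, given that $(\alpha_j,\alpha_k)=(\alpha_k,\alpha_l)=1$.

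The trace of $r_jr_kr_l$ on the span of the three roots is $|z|^2-1-\bar z$. This product is a Coxeter element of $G(p,p,3)$, whose degrees are $3,p,2p$. Its eigenvalues on that span are therefore $q$ and $\pm e^{-\pi i/p}$. Since $|z|^2=2+q+\bar q$, we obtain $z=1+q$. ∎

**2.3.** Let $\mathcal T\cong D^b(A_{p-1})$ be the stable category of $p$-complexes. Its indecomposable objects are the cyclic $p$-complexes $N_{a,b}$ occupying degrees $a,\dots,b$, with $0\le b-a\le p-2$. We write $\mu$ for mass. It is subadditive on exact triangles [Ik2].

**Lemma 2.2.** *There is a stability condition on $\mathcal T$, with central charge $Z_0$, in which each $N_{a,b}$ is stable and*
$$\phi(N_{a,b})=-\frac{a+b}p,\qquad \mu(N_{a,b})=\frac{\sin\big((b-a+1)\pi/p\big)}{\sin(\pi/p)} .$$
*Tensor products of semistable objects are semistable; phases add, and masses multiply. Duality reverses phases, and the Serre functor $S_{\mathcal T}$ raises them by $1-2/p$.*

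*Proof.* Put $Z_0(N)=\sum_k q^{-k}\dim N^k$. We have $N_{a,b}[1]=N_{b-p+1,a-1}$ and $S_{\mathcal T}N_{a,b}=N_{b-p+2,a}$. A non-zero map $N_{a,b}\to N_{a',b'}$ requires $a'\le a$ and $b'\le b$. This proves everything except the statement on products.

Let $N$ be indecomposable of dimension $k<p$, with generator $\nu$, and let $\xi$ generate $X$. Then $\partial^k(\nu\otimes\xi)\neq0$, because $1+q+\dots+q^{k-1}\ne0$. As $N\otimes X$ has two generators, it is a sum of cyclic $p$-complexes of dimensions $k+1$ and $k-1$, and these have the same central degree. Every indecomposable is therefore a summand of a tensor power of $X$, up to a grading shift. The statement follows. ∎

In particular, non-zero objects have mass at least $1$, with equality precisely for the invertible ones.

**2.4.** An $A$-module is a family of $p$-complexes $M_j$ with associative unital maps $A_{jk}\otimes M_k\to M_j$. We define $\mathcal D$ as the quotient of the bounded derived category of $A$-modules by the objects whose components are all perfect, that is, zero in $\mathcal T$. The category $\mathcal T$ acts on $\mathcal D$ on the right.

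Let $E_k$ be the module $(A_{jk})_j$. The functors $E_k\otimes-$ and $M\mapsto M_k$ are exact and adjoint, and they descend to the quotients. Hence
$$\operatorname{Hom}_{\mathcal D}(E_k\otimes N,M)=\operatorname{Hom}_{\mathcal T}(N,M_k).$$
Write $\langle E\rangle=E\otimes\mathcal T$. Induction on the largest $k$ with $M_k\ne0$ shows that $\langle E_1\rangle,\dots,\langle E_n\rangle$ form a semiorthogonal decomposition of $\mathcal D$. Thus $\mathcal D$ is proper and has a full exceptional collection.

Since $\mathcal T$ is saturated [BK], the functor $N\mapsto\operatorname{Hom}(E\otimes N,M)$ is represented by an object $\hom(E,M)\in\mathcal T$. Rigidity gives $\hom(E,M\otimes N)=\hom(E,M)\otimes N$.

From now on, $E$ is called *exceptional* if $\hom(E,E)=\mathbf 1$. A pair $(E,F)$ of such objects is *exceptional* if $\hom(F,E)=0$. The exceptional objects of $\langle E\rangle$ are the $E\otimes N$ with $N$ invertible. As usual, the braid group on $n$ strands acts on exceptional collections by the mutations
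$$(E,F)\mapsto(L_EF,E),\qquad L_EF=\operatorname{Cone}\big(E\otimes\hom(E,F)\to F\big).\tag{2.3}$$

Define $\operatorname{cl}(E_j\otimes N)=Z_0(N)\,\alpha_j$. Lemma 2.1 gives
$$(\operatorname{cl}E,\operatorname{cl}F)=Z_0(\hom(E,F))+\overline{Z_0(\hom(F,E))}.\tag{2.4}$$
Thus $\operatorname{cl}(L_EF)$ is the reflection of $\operatorname{cl}F$ in $\operatorname{cl}E$. If we apply (2.3) each time we cross a wall as in (2.1), the classes of our objects therefore remain roots of the reflections $r_j$.

**2.5.** An exceptional pair $(F_0,F_1)$ extends by mutation to a *helix* $(F_k)_{k\in\mathbb Z}$, with triangles
$$F_{k-1}\to F_k\otimes X_k\to F_{k+1},\qquad X_k=\hom(F_k,F_{k+1}).\tag{2.5}$$
Here $X_{k-1}$ is dual to $X_k$, and $\hom(F_{k+1},F_{k-1})=\mathbf 1[-1]$.

Call the pair *dihedral of order $m$* if $\mu(X_0)=2\cos(\pi/m)$. For $m=2$ this means that $X_0=0$. For $m\ge3$ the object $X_0$ is indecomposable, since its mass is less than $2$. It is then either invertible, with $m=3$, or equal to $X$ up to an invertible factor, with $m=p$.

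Put $\epsilon_k=0$ for even $k$ and $\epsilon_k=\phi(X_0)$ for odd $k$, with all $\epsilon_k=0$ if $m=2$.

**Lemma 2.3.** *(a) Suppose the pair is dihedral of order $m$. Then $\hom(F_j,F_k)$ is stable of phase $\epsilon_k-\epsilon_j$ for $0\le k-j\le m-2$, and vanishes for $k-j=m-1$. Moreover $F_{k+m}\cong F_k\otimes N$, with $N$ invertible of phase $1+\epsilon_{k+m}-\epsilon_k$.*

*(b) Conversely, if $\langle F_{k+m}\rangle=\langle F_k\rangle$ for all $k$ and $|Z_0(X_0)|=2\cos(\pi/m)$, then the pair is dihedral of order $m$.*

*Proof.* The objects $H_k=\hom(F_0,F_k)$ satisfy $H_{-1}=0$ and $H_0=\mathbf 1$, and they lie in triangles
$$H_{k-1}\to H_k\otimes X_k\to H_{k+1}.$$
The first arrow corresponds by duality to the second arrow of the preceding triangle.

In case (a), suppose inductively that the latter is a split surjection onto a stable object. Then the first arrow is a non-zero map from a stable object to a semistable object of the same phase, so it is split injective. The decomposition in the proof of Lemma 2.2 now shows that $H_{k+1}$ is stable, of mass $\sin((k+2)\pi/m)/\sin(\pi/m)$, until we reach $H_{m-1}=0$.

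The same argument applies with any $F_j$ in place of $F_0$. Hence $F_{k+m}$ lies in the right orthogonal of $\langle F_{k+1}\rangle$ within the subcategory generated by the pair, and this is $\langle F_k\rangle$. The phase of $N$ is read off from $\hom(F_{k+2},F_{k+m})=N[-1]$.

In case (b) we have $H_{m-1}=0$ and
$$\mu(X_0)\,\mu(H_k)\le\mu(H_{k-1})+\mu(H_{k+1}).$$
Multiply by $\sin((k+1)\pi/m)$ and sum over $0\le k\le m-2$. This gives $\mu(X_0)\le2\cos(\pi/m)$. The reverse inequality is $\mu\ge|Z_0|$. ∎

**2.6.** The next result is the algebraic input to the main theorem.

**Proposition 2.4.** *The semiorthogonal decomposition obtained by mutating along a path from $C_0$ to a chamber $C$ depends only on $C$. Its $j$-th and $(j+1)$-th objects form a dihedral pair, whose order is the order of $r_jr_{j+1}$.*

*Proof.* Write $\mathcal D=\operatorname{per}B$, with $B$ a smooth proper dg algebra. For an integer $d$, let $\Lambda=B\oplus B^\vee[-d]$ be the trivial extension, and let $\Phi\colon\mathcal D\to\operatorname{per}\Lambda$ be induction. The target is $d$-Calabi–Yau, and the right adjoint satisfies $\Phi^R\Phi=\mathrm{id}\oplus S[-d]$.

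The restriction of $\Phi$ to an admissible subcategory $\mathcal A$ has cotwist $S_{\mathcal A}[-d]$. It is therefore spherical, and its twist $T_{\mathcal A}$ is an autoequivalence [Ad, AL]. For $M\in\mathcal D$ there is a triangle
$$\Phi(L_{\mathcal A}M)\to T_{\mathcal A}\Phi M\to\Phi(M')[1-d].$$
Here $M'$ is the image of $SM$ under the right adjoint projection to $\mathcal A$, so it vanishes when $\operatorname{Hom}(M,\mathcal A)=0$. This triangle has two consequences.

1. For an exceptional pair $(E,F)$ we have $T_{\langle L_EF\rangle}\cong T_{\langle E\rangle}T_{\langle F\rangle}T_{\langle E\rangle}^{-1}$. Thus mutation acts on twists by Hurwitz moves.
2. For fixed $M$ and $d\gg0$, we have $\operatorname{Hom}^k(\Phi B,T_{\mathcal A}\Phi M)=\operatorname{Hom}^k(B,L_{\mathcal A}M)$ whenever $k\le d/2$. Thus the twists $T_{\mathcal A}$, taken for all $d$, determine $\mathcal A=\ker L_{\mathcal A}$.

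We claim that the twists $T_j=T_{\langle E_j\rangle}$ satisfy the relations of (B3). The Artin relation of length $m$ says that the $m$-th power of a Hurwitz move fixes a pair, so it follows from Lemma 2.3(a).

For the triangle write $\mathsf a,\mathsf b,\mathsf c$ for $T_j,T_k,T_l$. The pair $(E_j,L_{E_k}E_l)$ is exceptional, and
$$\hom(E_j,L_{E_k}E_l)=\operatorname{Cone}(\mathbf 1\to X)=L$$
is invertible. So $\mathsf a$ satisfies the Artin relation of length three with $\mathsf{bcb}^{-1}=\mathsf c^{-1}\mathsf{bc}$. Equivalently, $\mathsf y=\mathsf{cac}^{-1}$ satisfies it with $\mathsf b$. Using $\mathsf{ca}=\mathsf{yc}$ we find
$$\mathsf{bcabca}=\mathsf{bybcba}=\mathsf{ybycba}=\mathsf{ybcbab}=\mathsf{ycbcab}=\mathsf{cabcab},$$
which is (2.2).

Hence $s_j\mapsto T_j$ defines a homomorphism on $B(W)$. By the first consequence, it sends the generators of any chamber to the twists of the mutated collection. By the second, these generators determine the decomposition.

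Finally, let $m$ be the order of $r_jr_{j+1}$. By (B2), the $m$-th power of the move (2.1) fixes the generators, and hence the decomposition. Now apply Lemma 2.3(b), using (B2) and (2.4) to compute $|Z_0(X_0)|$. ∎

## 3. Exponential periods

This section contains the analytic part of the proof. It concerns the entire function
$$P\colon Y\to V,\qquad P(y)=(c-1)^{-1}\int_\gamma e^{-\lambda}x(y,\lambda)\,d\lambda .$$

**3.1.** We begin by decomposing the contour.

**Lemma 3.1.** *If $y$ lies in a chamber and $\alpha$ is a root of $r_j$, then*
$$\alpha(P(y))=\int_{u_j}^{u_j+\infty}e^{-\lambda}\alpha(x(y,\lambda))\,d\lambda.$$

*Proof.* Choose roots $\beta_j$ of the $r_j$, and write $r_jx=x-\beta_j(x)\beta_j^\vee$. Let $I_j$ be the stated integral for $\beta_j$, and put $e_j=r_1\cdots r_{j-1}\beta_j^\vee$. From $\gamma=\gamma_1\cdots\gamma_n$ we get $\int_\gamma e^{-\lambda}x\,d\lambda=-\sum I_je_j$. Also $(c-1)P=-\sum\beta_j(P)e_j$. The $e_j$ span the image of $c-1$, so they form a basis. ∎

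For $R>0$, let $y_R$ be the image of $y$ under the scaling action of $R^{1/h}$. Its critical values are $Ru_j$. The lemma gives
$$\alpha(P(y_R))=R^{1+1/h}e^{-Ru_j}\int_0^\infty e^{-Rt}\,\alpha(x(y,u_j+t))\,dt.\tag{3.1}$$
If $u_j$ is a simple critical value, then $\alpha(x(y,u_j+t))=g(y)\,t^{1/2}(1+O(t))$. The coefficient $g$ is holomorphic, non-zero, and homogeneous of degree $1-h/2$. Laplace's method gives
$$\alpha(P(y_R))=\Gamma(\tfrac32)\,R^{1/h-1/2}\,g(y)\,e^{-Ru_j}\,(1+o(1)).\tag{3.2}$$
This holds uniformly on compact subsets of the closed chamber on which $u_j$ stays simple.

**3.2.** These asymptotics determine the Jacobian of the period map.

**Proposition 3.2.** *The map $(y,b)\mapsto e^bP(y)$ is a local isomorphism.*

*Proof.* We must show that the entire function $J=\det(P,\partial_1P,\dots,\partial_{n-1}P)$ has no zeroes. By Cauchy's estimates we may differentiate (3.2) inside a chamber. Since $\sum u_j=0$, we find
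$$J(y_R)\sim \text{const}\cdot R^{a/h}\,g_1\cdots g_n\,\det(1,\partial_1u,\dots,\partial_{n-1}u),\qquad a=n+\tfrac{nh}2-\sum_j d_j .$$
The determinant on the right is non-zero by (B1). The discriminant has degree $nh=2\sum(d_j-1)$, so $a=0$. Thus $J(y_R)$ has a finite non-zero limit.

For $y\notin\mathcal K$, the function $z\mapsto J(z\cdot y)$ is entire, of order at most $h$, and bounded on all but finitely many rays. By the Phragmén–Lindelöf principle it is constant. Hence $J\equiv J(0)\neq0$. ∎

**3.3.** Now take $y_0\in U\cap\mathcal K$, with $u_j=u_{j+1}=\lambda_0$. By (B1) and (B2), the stabiliser of $x(y_0,\lambda_0)$ is the dihedral group generated by $r_j$ and $r_{j+1}$. Let $2m$ be its order.

If $m=2$, then $\Delta$ has two smooth branches at $(y_0,\lambda_0)$, each transverse to the $\lambda$-direction. The coefficients $g$ extend without zeroes, and (3.2) holds uniformly near $y_0$.

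Suppose that $m\ge3$. Choose a basis $x_1,x_2$ for the span of the roots of the stabiliser, such that its invariants are $F=x_1x_2$ and $G=x_1^m+x_2^m$. These are holomorphic functions of $(y,\lambda)$ near $(y_0,\lambda_0)$, and
$$G^2-4F^m=\text{unit}\cdot(\lambda-u_j)(\lambda-u_{j+1}).\tag{3.3}$$
Hence $\partial G/\partial\lambda\neq0$ at $(y_0,\lambda_0)$, and we normalise it to be $1$. We may then assume that $x_1\sim t^{1/m}$ and $x_2=o(t^{1/m})$ at $(y_0,\lambda_0+t)$.

For a root $\alpha$ of the stabiliser, let $\alpha^\circ$ be the coefficient of $x_1$ in $\alpha$. Let $\alpha,\beta$ be roots of $r_j,r_{j+1}$ with $(\alpha,\beta)=2\cos(\pi/m)$. The monodromy around $\lambda_0$ is $r_jr_{j+1}$, so $(r_jr_{j+1}\beta)^\circ=e^{-2\pi i/m}\beta^\circ$. Since $r_jr_{j+1}\beta=2\cos(\pi/m)\alpha-\beta$, we obtain
$$\beta^\circ=e^{\pi i/m}\alpha^\circ.\tag{3.4}$$

Put $w=u_j-u_{j+1}$ and $\kappa=\frac12-\frac1m$.

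**Lemma 3.3.** *Fix $\varepsilon>0$. For $y$ in the chamber and close to $y_0$, and for small $t>0$, the functions*
$$\Phi_+(t)=\alpha(x(y,u_j+t))/\alpha^\circ,\qquad\Phi_-(t)=\beta(x(y,u_{j+1}+t))/\beta^\circ$$
*have modulus at least a constant times $t^{1/2}$, and satisfy*
$$-\kappa\arg w-\varepsilon\le\arg\Phi_+\le\varepsilon,\qquad-\varepsilon\le\arg\Phi_-\le\kappa(\pi-\arg w)+\varepsilon.$$
*As $t\to0$, their arguments tend to limits within $\varepsilon$ of $-\kappa\arg w$ and $\kappa(\pi-\arg w)$ respectively.*

*Proof.* We treat $\Phi_+$; for $\Phi_-$ replace $w$ by $-w$. Let $\lambda_1$ be the midpoint of $u_j$ and $u_{j+1}$.

Consider first the model in which $G=\lambda-\lambda_1$ and $F$ is independent of $\lambda$. Put $z=t/w$ and $\cosh\tau=1+2z$. Solving for $x_1$ and $x_2$ gives
$$\Phi_+=2\,(t/4)^{1/m}\,\Psi(z),\qquad\Psi(z)=z^{-1/m}\sinh(\tau/m).$$
The function $\arg\Psi$ is bounded and harmonic on the lower half-plane, and vanishes for $z>0$. For $z<0$ we have $\tau\in-i(0,\pi]$ or $\tau\in\mathbb R_{>0}-i\pi$. Hence $\arg\sinh(\tau/m)\in[-\frac\pi2,-\frac\pi m]$ there, and so $\arg\Psi\in[-\kappa\pi,0]$. The maximum principle gives
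$$\kappa\arg z\le\arg\Psi(z)\le0.$$
Moreover $\Psi(z)\sim\frac2mz^\kappa$ at $0$, and $|\Psi|$ is bounded below away from $0$. This proves the lemma for the model, with $\varepsilon=0$.

It remains to show that the ratio of $\Phi_+$ to its model tends to $1$ as $(y,t)\to(y_0,0)$. Let $F_1,G_1$ be the values at $\lambda_1$. Evaluating (3.3) and its derivative there gives
$$G_1^2-4F_1^m=O(|w|^2),\qquad G_1=O(|F_1|^{m-1}+|w|^2).$$
Since $m\ge3$, it follows that $F_1^m=O(|w|^2)$ and $G_1=o(|w|)$.

Put $\varrho=t+|w|$, and divide $\lambda-\lambda_1$ by $\varrho$ and $x_1,x_2$ by $\varrho^{1/m}$. In the new coordinates the derivative of $F$ is $O(\varrho^{1-2/m})$. So every sequence $(y,t)\to(y_0,0)$ has a subsequence along which the rescaled pair $(F,G)$ converges locally uniformly to a model. The rescaled functions $\Phi_+^2/t$ converge too; if $t/\varrho\to0$, use that they are holomorphic near $t=0$.

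Every limit point of the ratio is therefore a $2m$-th root of unity, determined by the choice of branch. The ratio is continuous and tends to $1$ when $y=y_0$, so it tends to $1$ in general. ∎

**3.4.** A central charge determines phases only modulo $2$, and we must choose lifts coherently. Let $E$ be an exceptional object in the $j$-th component of the decomposition of a chamber. Let $g_E$ be the coefficient $g$ for the root $\operatorname{cl}E$. Across the wall (2.1) both $x$ and $\operatorname{cl}F$ change by the reflection $r_j$, so $g_{L_EF}$ is the analytic continuation of $g_F$.

A *grading* is a choice, for every chamber and every such $E$, of a continuous real function $\vartheta_E$ with $g_E\in\mathbb R_{>0}\,e^{\pi i\vartheta_E}$, subject to two rules.

* **(G1)** $\vartheta_{E\otimes N}=\vartheta_E+\phi(N)$ for invertible $N$.
* **(G2)** Across a wall, $\vartheta_F$ continues to $\vartheta_{L_EF}$, and the functions of the unchanged objects continue to themselves.

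Near a point $y_0\in U\cap\mathcal K$ with $m\ge3$ there is a natural local choice for the colliding pair. The pairs which occur near $y_0$ are the pairs $(F_k,F_{k+1})$ of one helix. By (2.4) and (3.4), we can choose $\psi_0$ so that $(\operatorname{cl}F_k)^\circ$ has phase
$$\psi_k=\psi_0+\epsilon_k+k/m.$$
By Lemma 3.3 there is a branch with $|\vartheta_{F_k}-\psi_k|<\frac12$, and then
$$\vartheta_{F_{k+1}}-\vartheta_{F_k}-\phi(X_k)\to\tfrac1m+\kappa=\tfrac12\qquad\text{as }y\to y_0.\tag{3.5}$$

Rule (G1) holds by Lemma 2.3(a). Rule (G2) is clear for the unchanged object. For the other object, the rule replaces the left side of (3.5) by $1$ minus itself, and so selects the branch we have chosen. We call this local choice *standard*.

**Proposition 3.4.** *There is a grading which is standard near every point of $U\cap\mathcal K$ with $m\ge3$.*

*Proof.* For each chamber and each $j$, the choices satisfying (G1) form a torsor under $2\mathbb Z$. Mutations satisfy the braid relations. So by Proposition 2.4, rule (G2) assembles these into a $2\mathbb Z$-torsor over $\Delta^\circ=\Delta\setminus(\mathcal K\times\mathbb C)$. A grading is a section of it.

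The torsor is trivial over a neighbourhood of any $y_0\in U\cap\mathcal K$. This is clear for the simple critical values and when $m=2$, and otherwise the standard choice is a section. Every component of $\mathcal K$ meets $U$, as one sees by rotating a general point.

Each component of $\Delta^\circ$ is finitely covered by the complement of a hypersurface in a reflecting hyperplane. The fundamental group of this complement is generated by meridians, and we have just seen that these act trivially. The monodromy group of the torsor is thus a finite subgroup of $2\mathbb Z$. Hence a grading exists.

Near $y_0$, it differs from a standard choice by an even integer on each local branch of $\Delta$ at $(y_0,\lambda_0)$. If $m$ is odd there is one branch, and we absorb the integer into $\psi_0$.

If $m\ge4$ is even, then $m=p$ and there are two branches. Call the difference of the two integers the *defect*. It is measured by the limit in (3.5). It is unchanged when a third critical value passes the level of the double one, because mutating both objects through a third preserves $X_k$. There is a single conjugacy class of parabolic subgroups of type $I_2(p)$; for $G_{29}$ see [OT, Appendix C]. So the defect is a single integer, attached to the flat fixed by such a subgroup and to an ordering of its two classes of reflections.

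If $W$ is real, these classes are not conjugate in $W$. We then remove the defect by changing the grading on one component of $\Delta^\circ$. If $W$ is not real, the element $\operatorname{diag}(q,1,q^{-1})$ of the parabolic subgroup $G(p,p,3)$ preserves the flat and exchanges the two classes. The defect equals its own negative, so it vanishes. ∎

We fix such a grading for the rest of the paper.

## 4. Stability conditions

In this section we prove Theorem 1.1. We first lift $P(y_R)$ to a stability condition for $y\in U$ and $R\gg0$. We then extend the lift to all of $Y$, and show that it is proper.

**4.1.** We use the following standard facts [Br1], [BMS, Appendix A]. Stability of a fixed object is an open condition, and semistability is a closed one. The functions $\phi^\pm_\sigma(M)$ and $\log\mu_\sigma(M)$ are continuous in $\sigma$, uniformly in $M$. Two stability conditions with the same central charge are equal if their slicings are at distance less than $1$.

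For a non-zero seminorm $\nu$ on $K_0(\mathcal D)\otimes\mathbb R$, define the continuous function
$$\rho_\nu(\sigma)=\sup_{M\ \text{stable}}\frac{\nu(M)}{|Z(M)|}=\sup_{M\neq0}\frac{\nu(M)}{\mu_\sigma(M)} .$$
Write $\rho$ for this function when $\nu$ is a fixed norm. The deformation theorem says that $\sigma$ deforms over a ball of central charges of radius $\mathrm{const}/\rho(\sigma)$.

**Lemma 4.1.** *For $M\ne0$, the functions $\phi^+_\sigma(M)$, $-\phi^-_\sigma(M)$ and $\log\mu_\sigma(M)$ are plurisubharmonic on $\operatorname{Stab}(\mathcal D)$. So is $\log\rho_\nu$.*

*Proof.* A stable object of phase $\phi^+_\sigma(M)$ with a non-zero map to $M$ remains stable near $\sigma$. Its phase is a pluriharmonic minorant of $\phi^+(M)$, with equality at $\sigma$. This gives the submean inequality. The case of $\phi^-$ is dual. For the mass use the minorant $\log\sum|Z(M_a)|$, where the $M_a$ are the Harder–Narasimhan factors at $\sigma$.

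For $\rho_\nu$ it is enough to prove the maximum principle on a closed holomorphic disc $z\mapsto\sigma_z$, because we may multiply the central charges by $e^{f(z)}$ for any holomorphic $f$. Suppose that $a$ exceeds the boundary values of $\rho_\nu$, and that there are pairs $(z,M)$ with $M\neq 0$ semistable at $z$ and $\nu(M)\ge a|Z_z(M)|$.

All masses on the disc are at least some $\delta>0$. Choose such a pair $(z_0,M)$ whose mass exceeds the infimum over all such pairs by less than $\delta$. Let $K$ be the set of $z$ at which $M$ is semistable and $|Z_z(M)|\le|Z_{z_0}(M)|$. It is compact, non-empty and disjoint from the boundary.

The object $M$ is stable at every point of $K$. Otherwise one of its Jordan–Hölder factors would give a pair whose mass lies below the infimum. A minimum of $|Z_z(M)|$ on $K$ is therefore a non-zero local minimum, so $Z_z(M)$ is constant. But then $K$ is open, which is a contradiction. ∎

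**Proposition 4.2.** *Every connected component of $\operatorname{Stab}(\mathcal D)$ is Stein.*

*Proof.* A component is a Riemann domain over the space of central charges. By [DG], it is Stein provided that holomorphic maps to it extend from a Hartogs figure
$$\{|z|<\varepsilon\}\cup\{|w|>1-\varepsilon\}$$
to the unit polydisc. Here $z$ is a vector and $w$ is a scalar. The central charge extends by Hartogs' theorem.

Suppose that the lift has been extended to $\{|z|<t\}$ for some $t<1$, and fix $1-\varepsilon<r<1$. By Lemma 4.1, $\rho$ is bounded on $\{|z|<t,\ |w|\le r\}$ by its maximum on the compact set $\{|z|\le t,\ |w|=r\}$. The deformation theorem then allows us to increase $t$. ∎

**4.2.** We need a simple form of the gluing construction of [CP].

**Lemma 4.3.** *Let $(Z_a,\mathcal P_a)$ be stability conditions on the components of a semiorthogonal decomposition. Suppose that $\operatorname{Hom}(\mathcal P_a(\phi),\mathcal P_b(\psi))=0$ whenever $a<b$ and $\psi-\phi<1$. Then $\sum Z_a$, together with the extension closures $\mathcal P(\phi)$ of the $\mathcal P_a(\phi)$, is a stability condition. It depends continuously on the given ones.*

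*Proof.* Refine the semiorthogonal filtration of an object by Harder–Narasimhan filtrations. If two adjacent factors from different components have phases in the wrong order, their extension splits and we can exchange them. This sorts the filtration. The stable objects are those of the components, which gives the support property and continuity. ∎

Now let $(F_0,F_1)$ be a dihedral pair of order $m\ge3$, generating a subcategory $\mathcal D'$. Choose non-zero central charges $Z(F_0),Z(F_1)$, together with real lifts $\phi(F_0),\phi(F_1)$ of their phases. Put $Z(F\otimes N)=Z(F)Z_0(N)$, and define the *gap*
$$\theta=\phi(F_1)-\phi(F_0)-\phi(X_0).$$

By (2.5), the numbers $z_k=e^{-\pi i\epsilon_k}Z(F_k)$ satisfy
$$z_{k-1}+z_{k+1}=2\cos(\pi/m)\,z_k.$$
For $0<\theta<1$ they lie in anticlockwise order on an ellipse. So they have increasing phases $\phi_k$, with $\phi_0=\phi(F_0)$ and $\phi_{k+m}=\phi_k+1$. In this case we put $\phi(F_k)=\phi_k+\epsilon_k$ and $\delta_k=\phi_k-\phi_{k-2}\in(0,1)$. These definitions extend by continuity to $\theta=1$, where $\phi_1=\dots=\phi_m$.

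We say that a stability condition *respects* $F_k$ if $F_k\otimes N$ is semistable of phase $\phi(F_k)+\phi(N)$ for every indecomposable $N$.

**Proposition 4.4.** *For $\theta>0$ there is a stability condition on $\mathcal D'$, depending continuously on the data, which has central charge $Z$ and respects $F_0$ and $F_1$. For $\theta\ge1$ it is given by Lemma 4.3. For $\theta<1$ it is the unique stability condition with central charge $Z$ which respects every $F_k$.*

*Proof.* We have $\operatorname{Hom}(F_0\otimes N,F_1\otimes N')=\operatorname{Hom}(N,X_0\otimes N')$, so Lemma 4.3 applies when $\theta\ge1$. For $\theta\le1$, call a stability condition *good* if it respects every $F_k$.

For $M\in\mathcal D'$ put $M_k=\hom(F_k,M)$. The projections for the decomposition $\langle F_{k-1},F_k\rangle$ give a triangle
$$F_k\otimes M_k\to M\to F_{k-1}\otimes M_{k+1}[1].\tag{4.1}$$
Let $M$ be semistable of phase $\phi$ in a good stability condition. By adjunction, every summand of the left term maps non-trivially to $M$, and $M$ maps non-trivially to every summand of the right term. Applying this for all $k$ gives
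$$F_k\otimes M_k\in\mathcal P[\phi-1+\delta_k,\ \phi],\qquad F_{k-1}\otimes M_{k+1}[1]\in\mathcal P[\phi,\ \phi+1-\delta_{k+1}].\tag{4.2}$$
For $\theta<1$, two good stability conditions with the same data are thus at distance less than $1$, and so they are equal. We will show that the data with $0<\theta<1$ which admit a good stability condition form an open, closed and non-empty set.

*Openness.* By (4.2), the central charges of the objects $M_{k+1}$, for $M$ semistable of a fixed phase, lie in a strictly convex sector and vanish only if $M_{k+1}=0$. Now $M_{k+1}=0$ for $M=F_k\otimes N$. The same therefore holds for its Jordan–Hölder factors, so these lie in $\langle F_k\rangle$. As $N$ is stable, so is $F_k\otimes N$. There are finitely many such objects up to shift, and so goodness is an open condition.

*Closedness.* It suffices to bound $\rho$ locally uniformly in the data. Take $M$ semistable, and rotate so that $\phi=0$. Put $\xi_k=e^{\pi i\epsilon_k}Z_0(M_k)$. Then (4.1) and (4.2) give
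$$Z(M)=z_k\xi_k-z_{k-1}\xi_{k+1},\qquad\operatorname{Im}(z_k\xi_k)\le0 .$$
The first relation shows that $\xi_k=tz_{k-1}+O(|Z(M)|)$ for $1\le k\le m+1$, with $t$ independent of $k$. The second then gives
$$\operatorname{Im}(t\,z_kz_{k-1})\le O(|Z(M)|).$$
The phases of $z_kz_{k-1}$ advance by the steps $\delta_{k+1}<1$ through a total of $2$. These numbers therefore lie in no closed half-plane, and so $t=O(|Z(M)|)$. By (4.2) we have $\mu(M_k)=O(|\xi_k|)$. Hence the class of $M$ is $O(|Z(M)|)$, as required.

*Non-emptiness.* At $\theta=1$ the glued stability condition is good. Indeed, by Lemma 2.3(a), the triangle (4.1) with index $1$ writes each $F_k\otimes N$, for $1\le k\le m$, as an extension of semistable objects of the required phase. The objects $F_0\otimes N$ and $F_1\otimes N$ are stable, so they stay stable nearby.

Let $M=F_k\otimes N$ with $2\le k\le m-1$, of phase $\phi$. The phases of the glued stability condition form a discrete set. After a small deformation, the Harder–Narasimhan filtration of $M$ therefore lies in the original category $\mathcal P(\phi)$. Let $M'\subset M$ be a subobject there, with quotient $M''$. Then $M'_{k+1}=M''_{k+1}[-1]$. Since $\delta_{k+1}=0$, (4.2) shows that $F_{k-1}\otimes M'_{k+1}[1]$ lies in $\mathcal P(\phi)$.

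It follows that $\xi_{k+1}(M')/\xi_k(M)\le0$, and then that $\xi_k(M')/\xi_k(M)$ is real. After deforming to $\theta<1$ we obtain
$$\operatorname{Im}\frac{Z(M')}{Z(M)}=-\frac{\xi_{k+1}(M')}{\xi_k(M)}\,\operatorname{Im}\frac{z_{k-1}}{z_k}\le0 .$$
So $M$ stays semistable. This also proves continuity across $\theta=1$. ∎

For $m=2$ the category $\mathcal D'$ is a direct sum, and we use the direct sum stability condition for arbitrary data.

**4.3.** Take $y$ in a chamber, with exceptional collection $(E_j)$. By (3.2), for $R\gg0$ the central charge $P(y_R)$ gives $E_j$ a phase
$$\phi(E_j)=-R\operatorname{Im}u_j/\pi+\vartheta_{E_j}(y)+o(1).\tag{4.3}$$
These phases increase rapidly with $j$. So Lemma 4.3 glues the corresponding stability conditions on the $\langle E_j\rangle$. We call the result the *glued condition* at $(y,R)$.

**Proposition 4.5.** *For each compact $K\subset U$ there is a continuous family $\sigma(y,R)\in\operatorname{Stab}(\mathcal D)$ with central charge $P(y_R)$, defined for $y$ near $K$ and $R\ge R_K$. If $y$ lies in a chamber, then $\sigma(y,R)$ is the glued condition for all sufficiently large $R$.*

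*Suppose that $K\cap\mathcal K=\emptyset$. Then each $\sigma(y,R)$ respects the collection $(E_j)$ of some chamber whose closure meets $K$, with central charges (3.2) and phases (4.3). Moreover, every stable object $M$ is an iterated extension of objects $E_j\otimes N$ of total mass $O(|Z(M)|)$, uniformly in $y$ and $R$.*

*Proof.* Lifts of paths to $\operatorname{Stab}(\mathcal D)$ are unique, and the chambers are dense. So the family is unique, and it suffices to construct it near each $y_0\in U$. Inside a chamber this has been done.

Otherwise two critical values are level at $y_0$. We will construct a family on the corresponding subcategory $\mathcal D'$, and glue it to the other $\langle E_j\rangle$. To see that Lemma 4.3 applies, note that by (4.2) a semistable object of phase $\phi$ in any of these blocks is an extension of objects $E\otimes N$ with phases in $[\phi-1,\phi+1]$, where $E$ runs through a finite list. The group $\operatorname{Hom}(E\otimes N,E'\otimes N')$ vanishes when $\phi(N')-\phi(N)$ is below a fixed constant. For $E'$ in a later block than $E$, the difference $\phi(E')-\phi(E)$ grows linearly in $R$.

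*Case 1: $y_0$ lies on a wall.* We may assume $m\ge3$. The pairs on the two sides are $(F_0,F_1)$ and $(F_{-1}[1],F_0)$, where $F_0$ belongs to the right-hand critical value. Thus $Z(F_0)/Z(F_1)$ is exponentially small. By (2.5) and (G2), the formulae (3.2) and (4.3) hold for all three objects on a full neighbourhood of $y_0$, and $\phi(F_{-1}[1])-\phi(F_1)=o(1)$.

If $\theta$ is the gap of the first pair, the second therefore has gap $1-\theta+o(1)$. Apply Proposition 4.4 to the first pair where $\theta>\frac13$, and to the second where $\theta<\frac23$. The results agree on the overlap by uniqueness. In either chamber the relevant gap tends to $+\infty$, so we recover the glued condition.

The claim about masses is clear when the gap used is at least $1$. Otherwise $\delta_1=1-o(1)$, and $\delta_2$ (for the first pair) or $\delta_0$ (for the second) exceeds $\frac13-o(1)$. By (4.2), the outer terms of the corresponding triangle (4.1) then have phases in an interval of length $\frac34$. Their total mass is therefore $O(|Z(M)|)$.

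*Case 2: $y_0\in\mathcal K$.* For $m=2$ use (3.2) and the direct sum. For $m\ge3$, take $y$ near $y_0$ in the closure of a chamber with pair $(F_k,F_{k+1})$.

By Lemma 3.3, for small $t$ the integrands in (3.1) lie in acute sectors, and this range contributes at least a constant times $R^{-3/2}$. The rest of the integral is exponentially small. So the integrals are non-zero, and their arguments obey the bounds of Lemma 3.3 with a slightly larger $\varepsilon$. Together with (3.4), this defines phases satisfying
$$\big|\phi(F_l)+R\operatorname{Im}u/\pi-\psi_l\big|<\tfrac12,\qquad \theta-R\operatorname{Im}w/\pi\in[\tfrac1m-\varepsilon,\ \tfrac12+\varepsilon].\tag{4.4}$$
Here $l\in\{k,k+1\}$, and $u$ is the critical value belonging to $F_l$. Thus $\theta>0$, and Proposition 4.4 gives a continuous family on the closed chamber. The grading is standard at $y_0$, so this family eventually gives the glued condition inside the chamber.

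Where two closed chambers meet we have $\operatorname{Im}w=0$, and so $\theta<1$. The two stability conditions have the same central charge, so their sequences $\phi_l$ differ by a constant even integer. In each of them, $\phi_l-l/m$ oscillates by less than $1$. By (4.4), it is within $\frac12$ of $\psi_0-R\operatorname{Im}u/\pi$ for some $l$. The even integer is therefore zero, and the families agree. ∎

**4.4.** We now pass from infinity to the whole of $Y$.

**Lemma 4.6.** *Let $y_1\in U$. There are a relatively compact open subset $U'\subset U$ and an open neighbourhood $\Omega\subset Y$ of $0$, both containing $y_1$, with the following properties. The set $\Omega$ is star-shaped for the scaling action, and the germ at $y_1$ of every holomorphic function on $U'$ extends to $\Omega$.*

*Proof.* Let $\mathcal G\subset\mathfrak u$ be the set where the $\operatorname{Im}u_j$ take at least $n-1$ values. It is a tube, whose base is the complement of finitely many subspaces of codimension two. Exhaust it by relatively compact, connected, $S_n$-invariant open sets $\mathcal G_k$.

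For $u\in\mathcal G_k$, let $D_k(u)$ be the radius of the largest ball about $u$ to which the germs of all holomorphic functions on $\mathcal G_k$ extend. This is the boundary distance in the envelope of holomorphy, so $-\log D_k$ is plurisubharmonic [JP, Chapter 2].

The increasing limit $D$ of the $D_k$ does not depend on the exhaustion. It is therefore invariant under real translations, and satisfies $D(tu)=tD(u)$ for $t>0$. Hence $-\log D$ is convex along each line contained in the base. Through any point of the base there is such a line whose direction also lies in the base. By homogeneity and upper semicontinuity, $-\log D$ tends to $-\infty$ at both ends of this line. So $D\equiv\infty$.

Choose $k$ so that $\mathcal G_k$ contains the critical values of $y_1$, and choose a ball about $0$ containing $\mathcal G_k$. For $l\gg k$, every holomorphic function on $\mathcal G_l$ agrees on $\mathcal G_k$ with a holomorphic function on this ball. The extension of an invariant function is invariant.

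Let $U'$ and $\Omega$ be the subsets of $Y$ corresponding to $\mathcal G_l$ and to the ball. By (B1), $\mathbb C[Y]$ is a finite graded module over $\mathbb C[\mathfrak u]^{S_n}$, and it is free because it is Cohen–Macaulay. Expand a function on $U'$ in a basis of this module, and extend its coefficients. ∎

**Proposition 4.7.** *The map $P$ lifts to a holomorphic map $\Sigma\colon Y\to\operatorname{Stab}^q(\mathcal D)$. On each compact subset of $U$ we have $\Sigma(y_R)=\sigma(y,R)$ for $R\gg0$.*

*Proof.* Take $y_1$ in a chamber, and apply Lemma 4.6. For large $R$, the map $\sigma(-,R)$ sends $U'$ holomorphically to one component of $\operatorname{Stab}(\mathcal D)$. By Proposition 4.2, this component embeds as a closed submanifold of an affine space. The germ of the map at $y_1$ therefore extends to $\Omega$, and its central charge is still $P(y_R)$.

Thus $P$ lifts on the rescaled set $\Omega_R$, with value $\sigma(y_1,R)$ at $(y_1)_R$. These lifts are compatible, by uniqueness of lifting along the ray through $y_1$. The sets $\Omega_R$ exhaust $Y$, so we obtain a map $\Sigma\colon Y\to\operatorname{Stab}(\mathcal D)$. The last statement holds because $U$ is connected.

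Finally, $\operatorname{Stab}^q(\mathcal D)$ is the fixed locus of an automorphism of $\operatorname{Stab}(\mathcal D)$. This automorphism fixes the central charges $P(y)$ and the glued conditions. By uniqueness of lifts it fixes $\Sigma$. ∎

**4.5.** The central charge map $\operatorname{Stab}^q(\mathcal D)\to V$ is a local isomorphism, again by uniqueness of lifts. Let $\operatorname{Stab}_*^q(\mathcal D)$ be the component containing the image of $\Sigma$. We first prove the main theorem modulo the free and proper action of $\mathbb C$.

**Theorem 4.8.** *The induced map $\bar\Sigma\colon Y\to\operatorname{Stab}^q_*(\mathcal D)/\mathbb C$ is an isomorphism of complex manifolds.*

*Proof.* It is a local isomorphism by Proposition 3.2. We will show that it is proper. It is then a finite covering by a contractible manifold, and it has degree one because no non-trivial finite group acts freely on $\mathbb C^{n-1}$.

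Suppose that $\bar\Sigma$ converges along a sequence tending to infinity in $Y$. After passing to a subsequence, we can write its terms as $(z_k)_{R_k}$, with $R_k\to\infty$ and $z_k\to z\ne0$. By (B1), the critical values of $z$ are not all equal.

Choose a small disc centred at $z$ in a general complex line. Its boundary avoids $\mathcal K$ and $Y\setminus U$, which have real codimension two. Let $K\subset U\setminus\mathcal K$ be a thin connected compact neighbourhood of this circle. For large $k$, the translate of the disc centred at $z_k$ has its boundary in $K$. On $K$, the critical values form small clusters around those of $z$. Below, $a$ denotes a positive constant.

Suppose first that the imaginary parts at $z$ are not all equal. Let $\mathcal A$ be generated by the $\langle E_j\rangle$ belonging to the clusters of greatest imaginary part, and let $\mathcal B$ be generated by the others. These subcategories do not change across the walls which meet $K$. Fix non-zero objects $M\in\mathcal A$ and $M'\in\mathcal B$. There are finitely many chambers, so Proposition 4.5 gives
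$$\phi^+(M)-\phi^-(M')\le-aR$$
at $\Sigma(y_R)$, for $y\in K$ and $R\gg0$. By Lemma 4.1 the same holds for $y=z_k$. This is impossible, since the left side is a continuous function on $\operatorname{Stab}(\mathcal D)/\mathbb C$.

Suppose instead that the real parts at $z$ are not all equal. Let $\mathcal A$ be generated by the $\langle E_j\rangle$ belonging to the clusters of greatest real part. This too is unchanged across the walls which meet $K$, since a wall-crossing keeps the object belonging to the right-hand critical value.

Fix a non-zero object $M\in\mathcal A$, and a seminorm $\nu$ with kernel $K_0(\mathcal A)\otimes\mathbb R$. Proposition 4.5 gives
$$\mu(M)=O\Big(\max_{E_j\in\mathcal A}|Z(E_j)|\Big),\qquad\rho_\nu=O\Big(\max_{E_j\notin\mathcal A}|Z(E_j)|^{-1}\Big)$$
at $\Sigma(y_R)$, for $y\in K$. By (3.2), it follows that $\log\mu(M)+\log\rho_\nu\le-aR$ there. By Lemma 4.1 the same holds for $y=z_k$. Again the left side is a continuous function on $\operatorname{Stab}(\mathcal D)/\mathbb C$, so we have a contradiction. ∎

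**4.6.** It remains to restore the action of $\mathbb C$, and to examine the origin.

*Proof of Theorem 1.1.* Let $b\in\mathbb C$ act by multiplying central charges by $e^b$ and adding $\operatorname{Im}b/\pi$ to phases. The map
$$Y\times\mathbb C\to\operatorname{Stab}^q_*(\mathcal D),\qquad(y,b)\mapsto b\cdot\Sigma(y),$$
is a map of principal $\mathbb C$-bundles covering the isomorphism of Theorem 4.8. It is therefore an isomorphism, and its central charge is $e^bP(y)$. ∎

*Proof of Corollary 1.2.* Take a general point $y$ of a chamber, and put $\zeta=e^{2\pi i/h}$. Along the path $e^{i\tau}\cdot y$, for $0\le\tau\le2\pi/h$, the critical values make one full anticlockwise turn. The collection $(E_j)$ therefore undergoes the full twist of right mutations. By [BK], the resulting collection $(E_j')$ satisfies
$$S(E_j'\otimes N)\cong E_j\otimes S_{\mathcal T}N.$$

By homogeneity and (G2), we have $\vartheta_{E'_j}(\zeta\cdot y)=\vartheta_{E_j}(y)+2/h-1$. The corresponding integrals in Lemma 3.1 differ by the factor $-\zeta$. Comparing the glued conditions, and using Lemma 2.2, we find
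$$S\,\mathcal P_{\Sigma(\zeta\cdot y)}(\phi)=\mathcal P_{\Sigma(y)}\big(\phi+2-\tfrac2p-\tfrac2h\big),$$
with the matching relation between central charges, for $y$ in a non-empty open set. By analytic continuation this holds on all of $Y$. Now put $y=0$. ∎
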